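\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathb{Z}}
\renewcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\Teich}{\operatorname{\mathsf{Teich}}}
\newcommand{\Per}{\operatorname{\mathsf{Per}}}
\newcommand{\Gr}{\operatorname{Gr}_{++}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\par\noindent{\bf Proof:} }
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1:} }
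\newcommand{\done}{\ $\blacksquare$\par\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Almost ergodic complex structures\\[2mm] on hyperk\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a compact hyperk\"ahler manifold, $\Teich$ a component of its Teichm\"uller space, and $\Gamma$ the monodromy group. By a theorem of Verbitsky, the orbit of $I\in\Teich$ is dense exactly when the plane $\operatorname{Re}H^{2,0}(M,I)$ contains no non-zero integer class. For $b_2\geq6$ we find the scale at which an arbitrary orbit fills almost all of $\Teich$, with the optimal exponent. The scale is an explicit function of the lattice of integer classes in this plane, and it vanishes for the dense orbits. For $b_2\geq5$ we classify all closed $\Gamma$-invariant subsets of $\Teich$ and show that the moduli space is Noetherian. The proofs use a Torelli theorem: a projective hyperk\"ahler manifold whose Picard lattice has rank at least $3$ and large discriminant is isomorphic to all its hyperk\"ahler birational models.
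\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Dense and non-dense orbits}

In this paper $M$ is a compact hyperk\"ahler manifold of maximal holonomy with $n:=b_2(M)\geq5$, or a complex torus of dimension 2 (then $n=6$). The lattice $\Lambda:=H^2(M,\Z)$ carries the Bogomolov-Beauville-Fujiki form $q$, of signature $(3,n-3)$. For a torus, $q$ is the intersection form. We write $\Teich$ for one connected component of the space of complex structures of hyperk\"ahler type up to isotopy. The mapping classes preserving this component act on it through the monodromy group $\Gamma\subset O(\Lambda)$. These notions are reviewed in Section \ref{s:hk}.

A complex structure $I$ is {\bf ergodic} if $\Gamma I$ is dense in $\Teich$. The main theorem of \cite{V2}, as corrected in \cite{V3}, says that $I$ is ergodic if and only if the positive plane
\[ W_I:=\operatorname{Re}H^{2,0}(M,I)\subset H^2(M,\R) \]
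meets $\Lambda$ trivially. An ergodic manifold therefore occurs among the small deformations of every other manifold in its class.

This criterion does not say how close the remaining orbits come to being dense, or how they accumulate. We answer both questions.

\subsection{The scale of an orbit}

\begin{definition}
Let $m(I)\leq m'(I)$ be the successive minima of the quadratic form $q$ on $W_I\cap\Lambda$. We put $m'(I)=\infty$ if this lattice has rank at most 1, and $m(I)=\infty$ if it is zero. {\bf The scale} of $I$ is
\[
\eps(I):=\max\left\{m(I)^{-1/2},\ \big(m(I)m'(I)\big)^{-\frac{n-3}{4(n-2)}}\right\}.
\]
\end{definition}

Fix a Euclidean ball $U$, relatively compact in a chart of $\Teich$ on which the period map is injective. Let $\varphi_I(r)$ be the proportion of the volume of $U$ lying within distance $r$ of $\Gamma I\cap U$.

\begin{theorem}\label{t:scale}
Let $n\geq6$ and $0<\eta<1$. There are $C,c>0$ such that for every $I\in\Teich$ and $r>0$:
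\begin{description}
\item[(i)] if $r>\eps(I)^{1-\eta}$, then $\varphi_I(r)\geq1-C\eps(I)^c$;
\item[(ii)] if $r<\eps(I)^{1+\eta}$, then $\varphi_I(r)\leq C\eps(I)^c$.
\end{description}
\end{theorem}
\pf See Subsection \ref{ss:proof}. \done

The case $\eps(I)=0$ is the ergodicity theorem of \cite{V2,V3}, which we use and do not reprove. The condition $n\geq6$ holds for all known hyperk\"ahler manifolds. For example, take a K3 surface of Picard rank 20 whose transcendental lattice has minimum $m$ and determinant $D$. Its orbit fills the Teichm\"uller space at the scale $\max(m^{-1/2},D^{-19/80})$.

\begin{corollary}\label{c:all}
For $n\geq6$ there are $C,\kappa>0$ such that
\[ \dist(J,\Gamma I\cap U)\leq C\,m(I)^{-\kappa} \]
for all $J\in U$ and all $I\in\Teich$ with $m(I)>C$.
\end{corollary}
\pf Apply (i) with $\eta=1/2$. The uncovered set contains no ball of radius greater than a constant times $\eps(I)^{c/(2n-4)}$, and $\eps(I)\leq m(I)^{-3/8}$. \done

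One may ask whether the orbit covers all of $U$ at the scale $\eps(I)^{1-\eta}$. This is false, so the exceptional set in (i) cannot be removed.

\begin{theorem}\label{t:holes}
For each $J\in U$ of maximal Picard rank there are $c>0$ and non-ergodic $I_j$ with $m(I_j)\to\infty$ and $\dist(J,\Gamma I_j\cap U)\geq c\,m(I_j)^{-1/4}$.
\end{theorem}
\pf See Subsection \ref{ss:holes}. \done

\subsection{Topology of the moduli space}

For a primitive $\lambda\in\Lambda$ with $q(\lambda)>0$, let $\Teich_\lambda$ be the set of all $I$ such that $W_I$ meets $\Gamma\lambda$. By \cite{V3}, an orbit closure is $\Teich$, or a set $\Teich_\lambda$, or a single orbit of maximal Picard rank. We extend this classification to all closed invariant sets.

\begin{theorem}\label{t:closed}
For $n\geq5$, every proper closed $\Gamma$-invariant subset of $\Teich$ is a finite union of sets $\Teich_\lambda$ and orbits of maximal Picard rank. In particular, $\Teich/\Gamma$ is a Noetherian topological space.
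\end{theorem}
\pf See Subsection \ref{ss:closed}. \done

Homogeneous dynamics alone does not give Theorems \ref{t:scale} and \ref{t:closed}, because $\Teich$ is not homogeneous. A period determines a manifold only up to birational equivalence, and birational hyperk\"ahler manifolds need not be isomorphic \cite{De}. For non-maximal Picard rank this is overcome in \cite{V3} by finding horocycles in the K\"ahler cone. That construction needs the Picard rank to be non-maximal. We replace it by the following result.

\begin{theorem}\label{t:torelli}
For $n\geq5$ there is a number $\Delta_0$, depending only on the deformation class, with the following property. Let $(M,I)$ be projective, of Picard rank at least 3, and with $|\disc NS(M,I)|>\Delta_0$. Then all points of $\Teich$ with the same period as $I$ lie in $\Gamma I$. In particular, every hyperk\"ahler manifold birational to $(M,I)$ is isomorphic to it.
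\end{theorem}
\pf See Subsection \ref{ss:torelli}. \done

\begin{remark}
We do not prove Theorem \ref{t:scale} for $n=5$, and we do not treat tori of dimension at least 3. The best exponent in Corollary \ref{c:all} is at most $1/4$ by Theorem \ref{t:holes}. We do not determine it.
\end{remark}

\subsection{Earlier work and the method}

Orbit closures in the period space were classified in \cite{V3} and by Bakker and Lehn \cite{BL}. In the period space, Theorem \ref{t:closed} is a consequence of the theorem of Mozes and Shah \cite{MS}. Polynomial equidistribution rates for closed semisimple orbits, with unspecified exponents, are due to Einsiedler, Margulis and Venkatesh \cite{EMV} and, in the presence of a centralizer, to Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}. Ghosh, Gorodnik and Nevo \cite{GGN} study a different exponent, which measures how fast a typical dense orbit spreads as the norm of $\gamma\in\Gamma$ grows.

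To get the exact exponent we count pairs of nearby periods by Siegel's formula. This method goes back to Linnik; see \cite{ElMV} and \cite{BRS} for integer points on spheres. Here the local densities which appear are unbounded, and we control them on average. The passage from a set of moderate measure to a set of almost full measure by a spectral gap is used in the same way by Golubev and Kamber \cite{GK}. Theorem \ref{t:holes} is an analogue for planes of the repulsion of integer points on quadrics from rational directions; see Sardari \cite{Sa}.

Finiteness of the set of birational models is due to Markman and Yoshioka \cite{MY} and to Amerik and Verbitsky \cite{AV2}. Theorem \ref{t:torelli} shows that usually there is only one model. Its proof borrows from the theory of arithmetic reflection groups \cite{ABSW} the idea that a spectral gap restricts the chambers of a hyperbolic lattice.

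Constants in $\ll$, $\asymp$ and $O(\cdot)$ may depend on $\Lambda$, $\Gamma$, the deformation class, fixed compact sets and auxiliary exponents. They never depend on $I$.

\section{Hyperk\"ahler manifolds}\label{s:hk}

\subsection{Periods and K\"ahler chambers}

Put $E:=\Lambda\otimes\R$, and let $\Gr$ be the space of oriented positive planes in $E$. It has real dimension $2n-4$. {\bf The period map} $\Per:\Teich\to\Gr$ takes $I$ to $W_I$. For a torus it is an isomorphism, and the following statements hold with $\mathcal M=\emptyset$.

\begin{theorem}[\cite{H,V1,Ma,AV1,AV2}]\label{t:chambers}
The group $\Gamma$ has finite index in $O(\Lambda)$, and $\Per$ is a surjective, $\Gamma$-equivariant local diffeomorphism. There are a number $B\geq1$ and a $\Gamma$-invariant set $\mathcal M\subset\Lambda$ (the primitive MBM classes), with $-B\leq q(s)<0$ for $s\in\mathcal M$, such that the following holds. Taking K\"ahler cones identifies the fiber of $\Per$ through $I$, equivariantly, with the set of components of the positive cone of $I$ minus the hyperplanes $s^\perp$, $s\in\mathcal M\cap NS(M,I)$. The manifolds in this fiber are, up to isomorphism, the bimeromorphic hyperk\"ahler models of $(M,I)$.
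\end{theorem}

\begin{theorem}[\cite{MY,AV2}]\label{t:finite}
A projective $(M,I)$ has finitely many such models up to isomorphism. Hence the fiber through $I$ meets finitely many $\Gamma$-orbits.
\end{theorem}

\subsection{The monodromy group and its orbits}

\begin{theorem}[\cite{V3}]\label{t:orbits}
If $W_I\cap\Lambda=0$, then $\Gamma W_I$ is dense in $\Gr$. If $W_I\cap\Lambda=\Z\lambda\neq0$, its closure consists of all planes meeting $\Gamma\lambda$. If $W_I$ is rational, the orbit is closed. In all cases $\Per(\overline{\Gamma I})=\overline{\Gamma W_I}$.
\end{theorem}

The form $q$ is isotropic over $\Q$ by Meyer's theorem, and $\Spin(E)$ has real rank at least 2. Hence every finite index subgroup of $\Spin(\Lambda)$ is a congruence subgroup \cite{Ra,PR}. We fix a torsion-free $\Gamma_1\subset\Gamma$ which is the image of a principal congruence subgroup of $\Spin(\Lambda)$. It is a lattice in the connected group $G:=SO^+(E)$. We also fix an even integer $N_0$ divisible by the level and by $\disc\Lambda$.

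\section{K\"ahler chambers and the spectral gap}

In this section $(M,I)$ is projective, and $N:=NS(M,I)$ has signature $(1,k)$ with $k\geq2$. Let $\mathbb H\subset N_\R$ be the hyperbolic space of unit vectors in the positive cone. The hyperplanes $s^\perp$, $s\in\mathcal M\cap N$, are called {\bf walls}, and they cut $\mathbb H$ into {\bf chambers}. Orthogonal projection to $N_\R$ preserves the positive cone and the pairings with $N$. So these chambers correspond bijectively to the components in Theorem \ref{t:chambers}.

\subsection{Walls near a given point}

A point $\omega\in\mathbb H$ defines a Euclidean norm $|x|_\omega^2:=2q(x,\omega)^2-q(x)$, and $|q(x,y)|\leq|x|_\omega|y|_\omega$. Put $a:=1/(4\sqrt B)$. We call $\omega$ {\bf thick} if $|q(e,\omega)|\geq a$ for all non-zero isotropic $e\in N$. In that case every non-zero vector of $N$ has norm at least $a$.

\begin{lemma}\label{l:thick}
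Let $\Gamma_N\subset O^+(N)$ have finite index. In $\Gamma_N\backslash\mathbb H$, at least half of the volume of any union of chambers consists of thick points.
\end{lemma}
\pf Consider the horoballs $q(e,\omega)<2a$, where $e$ is a primitive isotropic vector in the closed positive cone. Integrality and the inequality $|q(x,y)|\leq|x|_\omega|y|_\omega$ show that they are disjoint, and that a wall $s^\perp$ can meet one only if $q(s,e)=0$. Inside a horoball, the chambers are therefore unions of geodesic rays tending to $e$. Along such rays, the region $a\leq q(e,\omega)<2a$ has $2^{k-1}-1\geq1$ times the volume of the region $q(e,\omega)<a$. The former region is thick. \done

\begin{lemma}\label{l:sphere}
There are $c_0>0$ and a function $\delta(R)$ tending to $0$ as $R\to\infty$, depending only on $k$ and $B$, with the following property. Let $R\geq2$, and let $\omega$ be a thick point of a chamber. Assume that the classes of the walls within distance $R+1$ of $\omega$ do not span $N_\R$. Then on the sphere of radius $R$ about $\omega$:
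\begin{description}
\item[(i)] the chamber of $\omega$ occupies a proportion at least $c_0$;
\item[(ii)] the points within distance 1 of a wall occupy a proportion at most $\delta(R)$.
\end{description}
\end{lemma}
\pf Use the norm $|\cdot|_\omega$. Choose a unit vector $t$ orthogonal to all these classes, with $q(t,\omega)\geq0$. In the affine chart $q(\cdot,\omega)=1$, the hyperbolic space is the unit ball about $\omega$, and our sphere $\mathbb S$ has Euclidean radius $\tanh R$.

\step1 Let $s_i$ be the classes of the walls within distance 1 of $\omega$, with signs chosen so that $q(s_i,\omega)>0$. They have bounded norms. Since $\omega$ is thick, they have bounded coordinates in a reduced basis of the lattice they generate. There are finitely many such sets of coordinates, and the convex hull of the $s_i$ misses $0$. Its distance from $0$ is therefore bounded below. So there is a unit vector $y$ with $q(s_i,y)\gg1$ for all $i$. Moving $\omega$ by a small fixed multiple of $y$, we find in the chamber a Euclidean ball $\beta$ of a fixed radius $2c_1$, lying in our chart inside $\mathbb S$.

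\step2 Consider the maps
\[ p\longmapsto\frac{p-ut}{1-u\,q(t,\omega)},\qquad u\geq0,\quad u\,q(t,\omega)<1. \]
They are translations or homotheties of ratio at least 1, and they preserve the sign of $q(s,\cdot)$ for all $s\perp t$. The images of the ball of radius $c_1$ concentric with $\beta$ form a connected unbounded set, which must meet $\mathbb S$. Hence some image of $\beta$ contains a ball of radius $c_1$ centered on $\mathbb S$. No wall separates the resulting cap of $\mathbb S$ from $\omega$. This proves (i).

\step3 For any $y\neq0$ and $\xi>0$, the proportion of $p\in\mathbb S$ with $|q(p,y)|\leq\xi|y|_\omega$ is $O(\xi^{1/2})$. Take $0<\xi<1$, and discard the points with $|q(p,t)|\leq\xi$. For any other $p$, one of the vectors $p_1=p\pm\xi t$ has $q(p_1)\geq\xi^2$.

Suppose that a wall $s^\perp$ passes within hyperbolic distance 1 of $p$. Then $s\perp t$, so $|q(s,p_1)|=|q(s,p)|\ll e^{-R}$. Together with $q(s)\geq-B$, this bounds $|s|_\omega$ in terms of $\xi$. By thickness there are at most $C(\xi)$ such classes $s$, and each accounts for a proportion $O(e^{-R/2})$ of $\mathbb S$. The total is $O(\xi^{1/2}+C(\xi)e^{-R/2})$, which gives (ii). \done

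\subsection{Uniqueness of the birational model}\label{ss:torelli}

We prove Theorem \ref{t:torelli}. Intersect the congruence subgroup defining $\Gamma_1$ with $\Spin(N_\Q)$, and let $\Gamma_N\subset\Gamma$ be the image. This group acts trivially on $N^\perp$, so it fixes the period. It suffices to show that it acts transitively on the chambers.

Let $\Sigma:=\Gamma_N\backslash\mathbb H$, with its probability measure $\mu$. This is a congruence hyperbolic manifold. By the theorems of Selberg, Jacquet-Langlands and Burger-Sarnak (see \cite{BS}), the non-zero spectrum of its Laplacian has a positive lower bound depending only on $k$. Let $A_R$ be the operator of averaging over spheres of radius $R$. On functions of mean zero it has norm at most $\theta(R)$, where $\theta$ depends only on $k$, $\theta(1)<1$, and $\theta(R)\to0$ as $R\to\infty$.

A wall within distance $R+1$ of $\omega$ has $|s|_\omega\ll e^R$. If such classes span $N_\R$, Hadamard's inequality gives $|\disc N|\ll e^{2(k+1)R}$. Thus, for fixed $R$ and large discriminant, Lemma \ref{l:sphere} applies at every thick point off the walls.

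Suppose there are at least two orbits of chambers. One of them has an image in $\Sigma$ of measure $\nu\leq1/2$. Let $f$ be the indicator function of this image. Lemmas \ref{l:thick} and \ref{l:sphere}(i) give
\[ c_0\nu/2\leq\langle A_Rf,f\rangle\leq\nu^2+\theta(R)\nu, \]
so $\nu\geq c_0/4$ when $R$ is large. Let $\mathcal W\subset\Sigma$ be the 1-neighborhood of the walls. Integrating $A_R1_{\mathcal W}$ over the thick part, we get $\mu(\mathcal W)/2-\theta(R)\leq\delta(R)$. Finally, $A_1f=f$ outside $\mathcal W$, whence
\[
(1-\theta(1))\,\nu/2\leq\langle f-A_1f,f\rangle\leq\mu(\mathcal W)\leq2\delta(R)+2\theta(R).
\]
This contradicts $\nu\geq c_0/4$ once $R$ is large in terms of $k$ and $B$. \done

\begin{corollary}\label{c:sat}
For all $I$ outside finitely many orbits of maximal Picard rank,
\begin{equation}\label{e:sat}
\overline{\Gamma I}=\Per^{-1}\big(\overline{\Gamma W_I}\big).
\end{equation}
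\end{corollary}
\pf If $W_I$ is not rational, Theorem \ref{t:orbits} shows that the periods with $NS=0$ are dense in $\overline{\Gamma W_I}$. Each has a single preimage, which lies in $\overline{\Gamma I}$. Since $\Per$ is open, \eqref{e:sat} follows.

If $W_I$ is rational, then $(M,I)$ is projective of Picard rank $n-2\geq3$. Theorem \ref{t:torelli} gives \eqref{e:sat} unless $W_I\cap\Lambda$ has bounded determinant. By reduction theory such planes form finitely many $\Gamma$-orbits, and Theorem \ref{t:finite} applies. \done

\section{Closed invariant subsets of the Teichm\"uller space}

\subsection{Closed orbits in a homogeneous space}

Let $X:=\Gamma_1\backslash G$, with its probability measure $\mu$ and a metric induced by a left-invariant metric on $G$. A point $x=\Gamma_1g$ defines a lattice $\Lambda_x:=g^{-1}\Lambda$. Fix a Euclidean norm on $E$ and a $q$-orthonormal pair $(w_1,w_2)$ spanning an oriented plane $W$. Let
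\[ H\cong SO^+(1,n-3),\qquad S\cong SO^+(2,n-3) \]
be the stabilizers of $(w_1,w_2)$ and of $w_1$. Then $\Gr=G/(H\times SO(2))$. The orbit of $I$ corresponds to the closed $(H\times SO(2))$-invariant set
\[ \mathcal O_I:=\{\Gamma_1g\ |\ gW\in\overline{\Gamma W_I}\}\subset X. \]

\begin{definition}
A {\bf primitive frame} is a basis $v=(v_1)$ or $v=(v_1,v_2)$ of a saturated positive definite sublattice of $\Lambda$. We write its Gram matrix as $T=\tau^t\tau$, with $\tau$ upper triangular with positive diagonal, and put $D:=\det T$. Let $\Gamma_v$ be the stabilizer of $v$ in $\Gamma_1$, and let $w$ be $(w_1)$ or $(w_1,w_2)$ accordingly. We set
\[ Y_v:=\{\Gamma_vg\ |\ g^{-1}v=w\tau\}\subset\Gamma_v\backslash G. \]
\end{definition}

This is an orbit of $S$ or of $H$ of finite volume, and it maps onto a closed orbit in $X$. We give it the invariant probability measure. If $v$ is a suitably oriented basis of $W_I\cap\Lambda$, the image of $Y_v$ lies in $\mathcal O_I$ by Theorem \ref{t:orbits}. By Moore's theorem, a non-trivial one-parameter unipotent subgroup $\{u_t\}\subset H$ acts ergodically on $Y_v$.

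\begin{lemma}\label{l:tight}
For each $\xi>0$ there is a compact subset of $X$ which carries at least $1-\xi$ of the measure of every $Y_v$.
\end{lemma}
\pf By Dani and Margulis \cite{DM}, there is a compact set in which each trajectory $\Gamma_1gu_t$ asymptotically spends at least $1-\xi$ of its time, unless $\{gu_tg^{-1}\}$ lies in a proper rational parabolic subgroup. There are countably many such subgroups. If the exception held on a set of positive measure in $Y_v$, one of them would contain a conjugate of $H$. Then $H$ would centralize a non-trivial split torus. But the centralizer of $H$ is compact. The ergodic theorem finishes the proof. \done

\subsection{The moduli space is Noetherian}\label{ss:closed}

We prove Theorem \ref{t:closed}. Let $F\subsetneq\Teich$ be closed and invariant. By Theorem \ref{t:orbits} and Corollary \ref{c:sat}, each orbit closure in $F$ is a set $\Teich_\lambda$ or a closed orbit. Chains of such sets have at most two terms, so $F$ is the union of the maximal ones. Suppose that there are infinitely many maximal ones, $\overline{\Gamma I_j}$. We may assume that \eqref{e:sat} holds for all $I_j$. Since $\Per$ is open, $F$ contains the preimage of the closure of $\bigcup_j\Gamma W_{I_j}$.

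Let $Y_j\subset\mathcal O_{I_j}$ be the closed orbit attached to a basis of $W_{I_j}\cap\Lambda$. By Lemma \ref{l:tight}, we may assume that the measures on the $Y_j$ converge to a probability measure. The Mozes-Shah theorem \cite[Theorem 1.1]{MS} says that the limit is the invariant measure on a closed orbit $\Gamma_1gL$ of a connected group $L\supset H$, and that $Y_j\subset\Gamma_1gLg_j$ for large $j$, with $g_j\to1$. In particular, $g_jHg_j^{-1}\subset L$.

We have $L\neq G$ because $F\neq\Teich$. By \cite[Theorem 2.1]{V3}, $L$ is $H$, or $H\times SO(2)$, or the stabilizer of a non-zero vector $w_0\in W$. In the first two cases $g_jW=W$. Then all the $W_{I_j}$ with large $j$ lie in one orbit, contrary to \eqref{e:sat}.

In the third case, Borel's density theorem shows that $gw_0$ is proportional to a primitive vector $\lambda\in\Lambda$. The planes $glW$, $l\in L$, are all the oriented positive planes containing $\lambda$, so $\Teich_\lambda\subset F$. Moreover, $g_jHg_j^{-1}$ fixes $w_0$, hence $w_0\in g_jW$ and $I_j\in\Teich_\lambda$ for all large $j$. This contradicts the choice of the $I_j$.

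Thus each closed subset of $\Teich/\Gamma$ is a finite union of closures of points. Chains of these closures have at most three terms, so the space is Noetherian. \done

\section{Siegel's formula and local densities}

From now on $n\geq6$. For a symmetric $r\times r$ matrix $Q$, let $Z_Q$ be the variety of linearly independent $r$-tuples $z$ of vectors with Gram matrix $Q$. The Gram map is a submersion at such tuples. Dividing $dz$ by $dQ$, we obtain an invariant measure $\vol_Q$ on $Z_Q(\R)$ and on each $Z_Q(\Q_p)$. For an invertible matrix $A$,
\begin{equation}\label{e:scaling}
\vol_{A^tQA}(\Omega A)=|\det A|^{n-r-1}\vol_Q(\Omega).
\end{equation}
We use the Tamagawa numbers of spin and orthogonal groups, for which see \cite{W}.

\subsection{The mean value over one orbit}

\begin{lemma}\label{l:first}
For a primitive frame $v$ and a Borel set $\Omega\subset Z_T(\R)$,
\[ \int_X\#(g^{-1}\Gamma_1v\cap\Omega)\,d\mu=c_v\vol_T(\Omega), \]
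where $D^{-\delta}\ll c_v\ll D^\delta$ for every $\delta>0$.
\end{lemma}
\pf The group $G$ is transitive on $Z_T(\R)$. The spin groups of $\Lambda$ and of $v^\perp$ have Tamagawa number 1 and satisfy strong approximation. Unfolding the integral gives $c_v=\prod_p\vol_T(K_pv)$, where the compact groups $K_p$ define our congruence subgroup.

For $p\nmid N_0$ the orbit map is smooth, so the factor is the size of the orbit modulo $p$ divided by $p^{\dim Z_T}$. It is $\asymp1$, and it is $1+O(p^{-2})$ if also $p\nmid D$. For $p\mid N_0$ the factor is $\asymp1$ by compactness of the set of primitive $p$-adic frames. \done

\subsection{An upper bound for tuples of vectors}

For an integer $4\times4$ matrix $Q$, let $d_2(Q)$ be the greatest common divisor of its $2\times2$ minors.

\begin{proposition}\label{p:siegel}
Let $\mathcal C\subset X$ be compact, and let $Q$ be an integer symmetric $r\times r$ matrix of corank at most 1, where $2\leq r\leq4$. Let $\Omega\subset Z_Q(\R)$ be a Borel set of tuples of norm at most $P$, with $P\geq2$. Then for every $\delta>0$
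\[
\int_{\mathcal C}\#(\Lambda_x^r\cap\Omega)\,d\mu(x)\ll P^\delta\vol_Q(\Omega)\cdot
\begin{cases}1,&r\leq3,\\ d_2(Q)^{1/2},&r=4.\end{cases}
\]
\end{proposition}

\noindent{\bf Proof. Step 1:} We may assume that $\Omega$ and $Z_Q(\Q)$ are non-empty. If $Q$ is degenerate, change the basis of $\Z^r$ so that the last vector spans the radical. This replaces $P$ by $P^{O(1)}$. In a tuple which is counted, $z_r=ie$ with $e$ primitive and $1\leq i\leq P^{O(1)}$. Replacing $z_r$ by $e$ preserves $Q$ and, by \eqref{e:scaling}, multiplies the volume by $i^{r+1-n}\leq1/i$. At the cost of a factor $O(\log P)$, we may therefore count only tuples with $z_r$ primitive. We call these {\bf admissible}. For non-degenerate $Q$ all tuples are admissible.

Let $\Delta\neq0$ be the determinant of the non-degenerate block of $Q$, and put $\Lambda_p:=\Lambda\otimes\Z_p$. For an admissible $z\in\Lambda_p^r$, the number $\Delta$ annihilates the torsion of $\Lambda_p/z\Z_p^r$. Let $\alpha_p$ be the $\vol_Q$-measure of the admissible tuples in $\Lambda_p^r$.

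\step2 By Witt's theorem, $Z_Q(\Q)$ is a single orbit of $SO(\Lambda_\Q)$. The stabilizer $G_z$ is a semidirect product of a special orthogonal group in $d$ variables and a unipotent group, where $d=n-r-\operatorname{corank}Q\geq1$. If $d=2$, let $\chi$ be the quadratic character of the binary form; its conductor is at most $P^{O(1)}$. Otherwise put $\chi=0$. Extend the integral to the adelic quotient of $SO(\Lambda_\Q)$ and unfold it, with convergence factors $1-\chi(p)/p$. We get the bound
\begin{equation}\label{e:unfold}
\ll V\cdot\vol_Q(\Omega)\prod_p\Big(1-\frac{\chi(p)}p\Big)\alpha_p.
\end{equation}
Here $V$ bounds the volume of the set of $h\in G_z(\Q)\backslash G_z(\A)$ for which $hg$ lies over $\mathcal C$, as $g^{-1}z$ ranges over the tuples being counted.

If $d\neq2$, then $V\leq2$. If $d=2$ and $\chi\neq1$, then $V\ll L(1,\chi)\ll\log P$. If $\chi=1$, the space $z^\perp$ contains two rational maximal isotropic subspaces. An element $h$ multiplies the adelic heights of their Pl\"ucker vectors by $|t|^{\pm1}$, where $t$ is its image in the split torus. When $hg$ lies over $\mathcal C$, both heights are between a positive constant and $P^{O(1)}$. So $\log|t|$ stays in an interval of length $O(\log P)$, and again $V\ll\log P$.

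For $p\nmid N_0\Delta$, the admissible tuples are those which are independent modulo $p$. Counting points over $\mathbb F_p$ shows that the corresponding factor of \eqref{e:unfold} is $1+O(p^{-2})$. For the other primes put $h:=2\operatorname{ord}_p(N_0\Delta)+h_0$, with a large constant $h_0$. By the divisor bound, it remains to show that
\begin{equation}\label{e:local}
\alpha_p\ll h^2\quad(r\leq3),\qquad\alpha_p\ll h^2|d_2(Q)|_p^{-1/2}\quad(r=4).
\end{equation}

\step3 By Step 1, the image of the differential of the Gram map at an admissible tuple contains $2N_0\Delta$ times every integral symmetric matrix. Hensel's lemma therefore gives
\[
\alpha_p\leq p^{hr(r+1)/2}\operatorname{meas}\{z\in\Lambda_p^r\ |\ \operatorname{Gram}(z)\equiv Q\bmod p^h\}.
\]
Let $T'$ be the upper left $2\times2$ block of $Q$. For $r=4$, a Jordan decomposition provides a basis of $\Z_p^4$ in which $|\det T'|_p\asymp|d_2(Q)|_p$, and we use this basis.

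Sort the pairs $(z_1,z_2)$ by the index $i$ of their span in its saturation. The lattice $\Z_p^2$ has at most $2i$ overlattices of index $i$, and the Gram map on primitive pairs has bounded density. By \eqref{e:scaling}, the pairs of index $i$ with Gram matrix $T'$ modulo $p^h$ have measure $\ll i^{4-n}p^{-3h}$. Summing over $i$ settles the case $r=2$.

Fix such a pair. For each further vector, the congruences on its products with $z_1,z_2$ define a set of measure $\ll ip^{-2h}$. This set is a union of cosets of $K:=\langle z_1,z_2\rangle^\perp\cap\Lambda_p$. The lattice $K$ has rank $n-2\geq4$. Since $\Lambda_p/K$ has rank 2, all but two elementary divisors of the Gram matrix of $K$ divide $N_0$. For $r=4$ we also have $|\disc K|_p^{-1}\asymp|\det T'|_p^{-1}i^{-2}$.

\step4 On each coset of $K^{r-2}$, detect the remaining congruences by additive characters. A normalized quadratic Gauss sum is at most the inverse square root of the index of the kernel of its bilinear form, whatever its linear term.

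For $r=3$, there are at most $p^x$ characters of order $p^x$, where $x\leq h$. Each gives a Gauss sum $\ll p^{-x}$. Hence $\alpha_p\ll h\sum_i i^{4-n}\cdot i\ll h$, the sum being over powers of $p$.

For $r=4$, the characters are given by symmetric $2\times2$ matrices. There are $O(p^{2x+y})$ of them whose elementary divisors have denominators $p^x\geq p^y$, where $x\leq h$. Use four elementary divisors of $K$ for the first denominator and two for the second. This bounds the Gauss sum by $O(p^{-2x-y}|\disc K|_p^{-1/2})$. Hence
\[
\alpha_p\ll h^2\sum_i i^{4-n}\cdot i^2\cdot i^{-1}|\det T'|_p^{-1/2}\ll h^2|d_2(Q)|_p^{-1/2}.
\]
This proves \eqref{e:local}. \done

We also need an estimate at the real place.

\begin{lemma}\label{l:real}
In a fixed space of signature $(1,n-3)$, define $\vol_Q$ as above. Uniformly in $Q$, the vectors of norm at most $\rho$ have $\vol_Q\ll\rho^{n-4}$, and the pairs of such vectors have $\vol_Q\ll\rho^{2n-10}$.
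\end{lemma}
\pf By scaling we may take $\rho=1$. A quadratic polynomial on a plane with leading part $-x^2-y^2$ pushes area forward to a bounded density. Slicing by planes parallel to a fixed maximal negative subspace gives the first bound. For a pair $(y_1,y_2)$, the condition on $q(y_1,y_2)$ confines $y_2$ to an affine hyperplane and contributes a factor $O(|y_1|^{-1})$. Since $n-3\geq3$, this hyperplane can be sliced in the same way. By the first bound, the shell $|y_1|\asymp2^{-j}$ then contributes $O(2^{-j(n-5)})$, which is summable. \done

\section{The scale of an orbit}

We write $A\lesssim A'$ if $A\ll D^\delta A'$ for every $\delta>0$, where $D$ is the Gram determinant of the frame under discussion. All frames are reduced, with $m:=q(v_1)$ and $m':=q(v_2)$. For a frame of length 2 we have $D\asymp mm'$.

\subsection{Pairs of nearby periods}

Let $v$ be a primitive frame of length $r$, and let $\rho$ be smaller than a suitable constant. Denote by $\Omega^r_\rho$ the set of orthonormal $r$-tuples $f$ whose components in $W^\perp$ have norm at most $\rho$, and whose components in $W$ are within $q$-distance $1/10$ of those of $w$. Put
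\[ F(\Gamma_1g):=\#\big(g^{-1}\Gamma_1v\cap\Omega_\rho^r\tau\big). \]
By \eqref{e:scaling}, $\vol_T(\Omega_\rho^r\tau)\asymp A$, where
\[
A:=(m\rho^2)^{(n-2)/2}\quad(r=1),\qquad A:=D^{(n-3)/2}\rho^{2n-4}\quad(r=2).
\]

For $f\in\Omega^r_\rho$ choose, measurably, an element $b(f)\in G$ within $O(\rho)$ of $SO(2)$ which takes $f$ to $w$. We call $\bigcup_fY_vb(f)\subset\Gamma_v\backslash G$ {\bf the $\rho$-tube} over $Y_v$. Its Haar measure is a product measure, and $F(x)$ is the number of its points above $x$. Lemma \ref{l:first} gives
\begin{equation}\label{e:first}
A\lesssim\int_XF\,d\mu\lesssim A.
\end{equation}
By Lemma \ref{l:tight}, we can fix a compact set $\mathcal C\subset X$ above which lies at least $9/10$ of every tube.

The function $F^2$ counts pairs of frames $(z,z')$. Let $\Pi_k$ be the contribution to $\int_{\mathcal C}F^2d\mu$ of the pairs whose vectors span a space of dimension $k$.

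\begin{proposition}\label{p:pairs}
One has $\Pi_r\lesssim A$. Moreover:
\begin{description}
\item[(i)] if $r=1$ and $m\rho^2\geq1$, then $\Pi_2\lesssim A^2$;
\item[(ii)] if $r=2$ and $m'\rho^2\geq1$, then $\Pi_3\lesssim A^2(m\rho^2)^{-(n-2)/2}$;
\item[(iii)] if $r=2$ and $m\rho^2\geq1$, then $\Pi_4\lesssim A^2$.
\end{description}
\end{proposition}
\pf Two frames with the same span differ by one of at most 12 automorphisms of $T$, so $\Pi_r\lesssim A$ by \eqref{e:first}. For the other terms we use Proposition \ref{p:siegel}. The Gram matrices involved have corank at most 1. This is clear in (i), and in (ii) and (iii) it holds because the complement of a positive plane is Lorentzian.

\step1 In (i), the Gram matrix is determined by the integer $x=q(z,z')$. Dividing both vectors by $\sqrt m$ produces a factor $m^{n-3}$ in the volume. Fix the components $u,u'\in W$ of the rescaled vectors. By Lemma \ref{l:real}, the components in $W^\perp$ contribute $O(\rho^{2n-10})$. Both $q(u)$ and $q(u')$ are $1+O(\rho^2)$, so $(u,u')$ ranges over a set of measure $O(\rho^4)$. Each $(u,u')$ occurs for $O(m\rho^2)$ integers $x$. The product of these factors is $m^{n-2}\rho^{2n-4}=A^2$.

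\step2 In (ii), the two planes share a primitive vector $\lambda=za=z'a'$, where $a,a'\in\Z^2$ are primitive. Put $t:=q(\lambda)=a^tTa=a'^tTa'$. Over $\mathcal C$ we have $t\leq D^{O(1)}$ by Cramer's rule. Given $a$, there are $\lesssim1$ choices of $a'$, by the divisor bound for binary forms. Complete $a$ and $a'$ to bases of $\Z^2$ of size $D^{O(1)}$. This gives bases $(\lambda,e)$ and $(\lambda,e')$ of the two lattices. We count the triples $(\lambda,e,e')$.

The only undetermined entry of their Gram matrix is $q(e,e')$. The components of $e$ and $e'$ orthogonal to $\lambda$ have square $D/t$, and the two planes are $O(\rho)$-close. So the component $y$ of $e'$ orthogonal to the first plane has norm $O(\rho\sqrt{D/t})$, and $q(e,e')$ takes $O(1+\rho^2D/t)$ values.

In the volume of the set of triples, the pair $(\lambda,e)$ contributes $O(A)$. The two linear conditions on $e'$ contribute $O(D^{-1/2})$. By Lemma \ref{l:real}, $y$ contributes $O((\rho^2D/t)^{(n-4)/2})$. Since $t\gg m|a|^2$ and $(n-4)/2\geq1$, we get
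\[
\Pi_3\lesssim\frac A{\sqrt D}\sum_a\Big(\frac{\rho^2D}t\Big)^{\frac{n-4}2}\Big(1+\frac{\rho^2D}t\Big)
\lesssim\frac A{\sqrt D}\Big(\frac{\rho^2D}m\Big)^{\frac{n-2}2}=\frac{A^2}{(m\rho^2)^{\frac{n-2}2}}.
\]

\step3 In (iii), the Gram matrix is
\[ Q=\begin{pmatrix}T&\Xi\\ \Xi^t&T\end{pmatrix},\qquad\Xi_{kl}=q(z_k,z'_l). \]
Write $z=f\tau$ and $z'=f'\tau$. Given $f$ and $\Xi$, the pair $f'$ is determined by its component in $f^\perp$, which has norm $O(\rho)$ and a prescribed Gram matrix. By \eqref{e:scaling} and Lemma \ref{l:real}, the volume for each $\Xi$ is
\begin{equation}\label{e:vol4}
\ll D^{n-5}\rho^{2n-4}\rho^{2n-10}.
\end{equation}

The matrix $\tau^{-t}\Xi\tau^{-1}$ is within $O(\rho^2)$ of a rotation by an angle of absolute value at most $1/2$. Its off-diagonal entries differ by $j/\sqrt D$, where $j:=\Xi_{12}-\Xi_{21}$. Hence $|j|\ll\sqrt D$, and $j$ determines the angle up to $O(\rho^2)$. For fixed $j$, the entries $\Xi_{11},\Xi_{12},\Xi_{22}$ lie in intervals of lengths $O(m\rho^2)$, $O(\sqrt D\rho^2)$ and $O(m'\rho^2)$. As $m\rho^2\geq1$, this leaves $O(D^{3/2}\rho^6)$ matrices $\Xi$.

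\step4 The same integer $j$ controls the local densities. The $2\times2$ minors of $Q$ include
\[ D,\qquad T_{11}T_{22}-\Xi_{12}^2,\qquad T_{11}T_{22}-\Xi_{21}^2,\qquad T_{12}^2-\Xi_{12}\Xi_{21}. \]
Therefore $j^2\equiv2D\equiv0\bmod d_2(Q)$. So $d_2(Q)^{1/2}$ is at most $\sqrt D$, and also at most $\gcd(D,j)$. The sum of the smaller of these two bounds over $|j|\ll\sqrt D$ is $\lesssim\sqrt D$. Together with \eqref{e:vol4}, this gives
\[ \Pi_4\lesssim\sqrt D\cdot D^{3/2}\rho^6\cdot D^{n-5}\rho^{4n-14}=A^2. \]
\done

\subsection{Filling the Teichm\"uller space}\label{ss:proof}

\begin{lemma}\label{l:expand}
Let $Y$ be $X$, or $Y_v$ for a frame $v$ of length 1, with its probability measure. Let $O\subset Y$ be $H$-invariant, and suppose that its $\rho$-neighborhood has measure $\nu>0$. Then for $R\geq1$ the complement of its $R\rho$-neighborhood has measure $\ll\nu^{-1}R^{-c}$, where $c>0$ depends only on $n$.
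\end{lemma}
\pf The groups $G$ and $S$ are simple of real rank at least 2. By \cite{Co}, a fixed tensor power of $L^2_0(Y)$ is tempered, and hence so is its restriction to $H$. Fix a symmetric probability measure $\beta$ on $H$ whose support is a compact neighborhood of 1. Since $H$ is not amenable, the spectral transfer principle \cite{Ne} shows that $\beta$ acts on $L^2_0(Y)$ with norm at most a constant $\theta<1$ independent of $Y$.

Take the largest convolution power of $\beta$ supported in $\{\|\operatorname{Ad}h^{\pm1}\|\leq R\}$. It has norm $O(R^{-c})$ on $L^2_0(Y)$, and its support moves the $\rho$-neighborhood of $O$ into the $R\rho$-neighborhood. Pairing the indicator functions of the first neighborhood and of the complement of the second gives the claim. \done

\begin{proposition}\label{p:mass}
There is a constant $C$ such that for every non-ergodic $I$ with $m(I)$ large, the $C\eps(I)$-neighborhood of $\mathcal O_I$ in $X$ has measure $\gg\eps(I)^\delta$ for every $\delta>0$.
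\end{proposition}
\pf Let $v$ be a suitably oriented reduced basis of $W_I\cap\Lambda$.

\step1 Suppose that $m'\leq m^{10}$, and take $\rho=\eps(I)$. By the definition of the scale, $m\rho^2\geq1$ and $A\gg1$. Proposition \ref{p:pairs} gives $\int_{\mathcal C}F^2\lesssim A^2$, while $\int_{\mathcal C}F\gtrsim A$. By the Cauchy-Schwarz inequality, $\mu\{F>0\}\gtrsim1$. This set lies within $O(\rho)$ of $\mathcal O_I$, and $D\leq\eps(I)^{-O(1)}$. This settles the first case.

In the remaining cases $\eps(I)=m^{-1/2}$. Now $D$ need not be bounded by a power of $m$, so we have to avoid the loss of $D^\delta$.

\step2 Suppose that $m^{10}<m'<\infty$. We show that at least $9/10$ of $Y_{v_1}$ lies within $O(m^{-1/2})$ of the image of $Y_v$. Take $\rho=m'^{-1/4}$ and put $A_1:=(m\rho^2)^{(n-2)/2}$. Then
\[ A/A_1\asymp m^{-1/2}m'^{(n-4)/4}\geq1. \]
On the part of $\Gamma_{v_1}\backslash G$ above $\mathcal C$, consider the function
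\[ F'(\Gamma_{v_1}g):=\#\big(g^{-1}\Gamma_{v_1}v\cap\Omega^2_\rho\tau\big). \]
Its integral is $\int_{\mathcal C}F\gtrsim A$. Its square counts pairs of frames with the same first vector, so $\int F'^2\leq\Pi_2+\Pi_3\lesssim A^2/A_1$. Hence the set $\{F'>0\}$ has measure $\gtrsim A_1$.

This set lies in the $\rho$-tube over $Y_{v_1}$, whose total measure is $\lesssim A_1$. If $F'(yb(f_1))>0$ with $y\in Y_{v_1}$, then some frame $(f_1,f_2)\tau$ is counted, and $b(f_1)f_2=w_2+O(\rho)$. So $y$ is within $O(\rho)$ of the image of $Y_v$. The $O(\rho)$-neighborhood of this image therefore has measure $\gtrsim1$ in $Y_{v_1}$. Apply Lemma \ref{l:expand} with $R=m'^{1/8}$. Since $R\rho\leq m^{-1/2}$ and $D\ll m'^2$, the claim follows for large $m$.

\step3 Suppose that $m^{10}<m'\leq\infty$. Let $Y^0\subset Y_{v_1}$ be the set found in Step 2, or all of $Y_{v_1}$ if $m'=\infty$. Now use the frame $(v_1)$ and $\rho=m^{-1/2}$, so that $D=m$ and $A=1$. Let $F^0\leq F$ count the points of the tube which lie over $Y^0$. Then $\int_{\mathcal C}F^0\gtrsim1$, and $\int_{\mathcal C}(F^0)^2\lesssim1$ by Proposition \ref{p:pairs}(i). Thus $\mu\{F^0>0\}\gg m^{-\delta}$ for every $\delta>0$. This set lies within $O(m^{-1/2})$ of $\mathcal O_I$. \done

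\noindent{\bf Proof of Theorem \ref{t:scale}:} For $\eps(I)=0$ the orbit is dense. For $\eps(I)$ bounded below, the statement is trivial with a large $C$. So we may assume that $\eps:=\eps(I)$ is positive and small, and hence that \eqref{e:sat} holds. In our chart, $\overline{\Gamma I}$ is then identified with $\overline{\Gamma W_I}$.

Choose a smooth section $\sigma$ of $G\to\Gr$ near $\Per(\overline U)$, and let $h$ range over a fixed ball in $H\times SO(2)$. The map $(J,h)\mapsto\Gamma_1\sigma(J)h$ has bounded multiplicity and Jacobian $\asymp1$. The distance from $\Gamma_1\sigma(J)h$ to $\mathcal O_I$ is comparable to the distance from $W_J$ to $\Gamma W_I$ when either is small. The points within $O(r)$ of $\partial U$ have volume $O(r)$. It therefore suffices to estimate the measures of neighborhoods of $\mathcal O_I$ in $X$.

Proposition \ref{p:mass} and Lemma \ref{l:expand}, with $R=\eps^{-\eta/2}$, show that all of $X$ except a set of measure $O(\eps^{c\eta/2-\delta})$ lies within $O(\eps^{1-\eta/2})$ of $\mathcal O_I$. Taking $\delta$ small proves (i).

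For (ii), we use that $\Gamma_1$ has finite index in $\Gamma$. The $r$-neighborhood of $\mathcal O_I$ is thus covered by boundedly many $SO(2)$-translates of $O(r)$-tubes over orbits $Y_{\gamma v_1}$, $\gamma\in\Gamma$. If $W_I$ is rational, the same holds with the orbits $Y_{\gamma v}$. By \eqref{e:first}, its measure is
\[
\ll m^\delta(mr^2)^{(n-2)/2},\quad\text{and, for rational }W_I,\quad\ll D^{\delta+(n-3)/2}r^{2n-4}.
\]
Use the first bound if $\eps=m^{-1/2}$, and the second otherwise. For $r<\eps^{1+\eta}$ and small $\delta$, the result is $O(\eps^c)$. \done

\subsection{Holes near a rational period}\label{ss:holes}

We prove Theorem \ref{t:holes}. Choose orthogonal non-zero integer vectors $u_1,u_2\in W_J$, and put $b:=q(u_2)/q(u_1)$. Let $\psi$ be the rational endomorphism of $W_J$ with $\psi u_1=u_2$ and $\psi u_2=-bu_1$. It is $\sqrt b$ times a rotation by a right angle. For a pair of vectors $y$ set
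\[ \Psi(y):=\big|\,q(y_2)-b\,q(y_1)+2\sqrt{-b}\;q(y_1,y_2)\big|. \]
For $y_1,y_2\in W_J$ we have $\Psi(y)^2=q(y_2-\psi y_1)\,q(y_2+\psi y_1)$. Suppose that $y_1,y_2$ lie in the projection of $\Lambda$ to $W_J$. Then the vectors $y_2\pm\psi y_1$ lie in a fixed lattice, and one of them is at least as long as $y_2$. Hence there is $c_2>0$ such that, for any $j$ with $q(y_2)\geq j^2/2$,
\begin{equation}\label{e:gap}
\Psi(y)=0\quad\text{or}\quad\Psi(y)\geq c_2j.
\end{equation}

Choose pairwise orthogonal non-isotropic integer vectors $z_1,z_2,z_3\in W_J^\perp$. For a large integer $j$, take an integer $l$ with $l^2|q(z_3)|=c_2j/2+O(\sqrt j)$, and put
\[ v_1:=ju_1+z_1,\qquad v_2:=ju_2+z_2+lz_3. \]
These vectors span a positive plane, which is the period of some $I_j$. Pairing with $z_1$ and $z_2$ shows that they generate a sublattice of bounded index in $W_{I_j}\cap\Lambda$. Thus $m(I_j)\asymp j^2$. Also, $\Psi(v)=c_2j/2+O(\sqrt j)$.

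Suppose that $\gamma W_{I_j}$ is at a small distance $r$ from $W_J$, and let $y$ be the projection of $\gamma v$ to $W_J$. The Gram matrices of $y$ and $v$ differ by $O(r^2j^2)$, and so do $\Psi(y)$ and $\Psi(v)$. By \eqref{e:gap}, $r^2j^2\gg j$. Therefore $r\gg j^{-1/2}\asymp m(I_j)^{-1/4}$. \done

{\small
\begin{thebibliography}{ELMW}

\bibitem[ABSW]{ABSW} I. Agol, M. Belolipetsky, P. Storm, K. Whyte, {\em Finiteness of arithmetic hyperbolic reflection groups}, Groups Geom. Dyn. 2 (2008).

\bibitem[AV1]{AV1} E. Amerik, M. Verbitsky, {\em Rational curves on hyperk\"ahler manifolds}, IMRN (2015), arXiv:1401.0479.

\bibitem[AV2]{AV2} E. Amerik, M. Verbitsky, {\em Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler geometry}, arXiv:1604.03927.

\bibitem[BL]{BL} B. Bakker, C. Lehn, {\em A global Torelli theorem for singular symplectic varieties}, J. Eur. Math. Soc. 23 (2021).

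\bibitem[BRS]{BRS} J. Bourgain, Z. Rudnick, P. Sarnak, {\em Spatial statistics for lattice points on the sphere I}, Bull. Iranian Math. Soc. 43 (2017).

\bibitem[BS]{BS} M. Burger, P. Sarnak, {\em Ramanujan duals II}, Invent. Math. 106 (1991).

\bibitem[Co]{Co} M. Cowling, {\em Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. 739 (1979).

\bibitem[DM]{DM} S. G. Dani, G. A. Margulis, {\em Asymptotic behaviour of trajectories of unipotent flows on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 101 (1991).

\bibitem[De]{De} O. Debarre, {\em Un contre-exemple au th\'eor\`eme de Torelli pour les vari\'et\'es symplectiques irr\'eductibles}, C. R. Acad. Sci. Paris 299 (1984).

\bibitem[ELMW]{ELMW} M. Einsiedler, E. Lindenstrauss, A. Mohammadi, A. Wieser, {\em Effective equidistribution of semisimple adelic periods and representations of quadratic forms}, preprint (2025).

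\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis, A. Venkatesh, {\em Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).

\bibitem[ElMV]{ElMV} J. Ellenberg, Ph. Michel, A. Venkatesh, {\em Linnik's ergodic method and the distribution of integer points on spheres}, in: Automorphic representations and $L$-functions, Tata Institute, 2013.

\bibitem[GGN]{GGN} A. Ghosh, A. Gorodnik, A. Nevo, {\em Diophantine approximation exponents on homogeneous varieties}, arXiv:1401.6581.

\bibitem[GK]{GK} K. Golubev, A. Kamber, {\em On Sarnak's density conjecture and its applications}, Forum Math. Sigma 11 (2023).

\bibitem[H]{H} D. Huybrechts, {\em Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999); erratum, 152 (2003).

\bibitem[Ma]{Ma} E. Markman, {\em A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Springer Proc. Math. 8 (2011).

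\bibitem[MY]{MY} E. Markman, K. Yoshioka, {\em A proof of the Kawamata-Morrison cone conjecture for holomorphic symplectic varieties of $K3^{[n]}$ or generalized Kummer deformation type}, IMRN (2015).

\bibitem[MS]{MS} S. Mozes, N. Shah, {\em On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[Ne]{Ne} A. Nevo, {\em Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups}, Math. Res. Lett. 5 (1998).

\bibitem[PR]{PR} G. Prasad, A. Rapinchuk, {\em Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).

\bibitem[Ra]{Ra} M. S. Raghunathan, {\em On the congruence subgroup problem}, Publ. Math. IH\'ES 46 (1976); part II, Invent. Math. 85 (1986).

\bibitem[Sa]{Sa} N. T. Sardari, {\em Optimal strong approximation for quadratic forms}, Duke Math. J. 168 (2019).

\bibitem[V1]{V1} M. Verbitsky, {\em Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013); erratum, arXiv:1908.11772.

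\bibitem[V2]{V2} M. Verbitsky, {\em Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. 215 (2015).

\bibitem[V3]{V3} M. Verbitsky, {\em Ergodic complex structures on hyperk\"ahler manifolds: an erratum}, arXiv:1708.05802.

\bibitem[W]{W} A. Weil, {\em Adeles and algebraic groups}, Progress in Math. 23, Birkh\"auser, 1982.

\end{thebibliography}
}
\end{document}
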